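\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\calO{\mathcal{O}}
\def\calP{\mathcal{P}}
\def\calW{\mathcal{W}}
\def\gothd{\mathfrak{d}}

\begin{document}
\title[Hasse invariants and Wall--Sun--Sun primes]{Eisenstein lifts of the Hasse invariant and Wall--Sun--Sun primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F=\QQ(\sqrt5)$. We prove that, for a positive proportion of the primes $p$, the Hilbert Eisenstein series of weight $p-1$ for $F$ lifts the Hasse invariant. Equivalently, $F$ is $p$-rational for a positive proportion of the primes, and a positive proportion of the primes are not Wall--Sun--Sun primes. In particular there are infinitely many such primes, a statement previously deduced from the $abc$ conjecture. The proof constructs rational numbers of small height that are congruent to the Fibonacci quotient, up to an explicit sign, modulo every prime in a long interval.
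\end{abstract}

\subjclass[2020]{11B39 (primary), 11F41, 11J72, 11R11 (secondary).}
\keywords{Hasse invariant; Hilbert Eisenstein series; $p$-rational fields; Wall--Sun--Sun primes}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field and $p\geq 5$ a prime. The Hilbert modular variety for $F$ carries in characteristic $p$ a form of parallel weight $p-1$ with $q$-expansion $1$, the \emph{total Hasse invariant}. Its factors, the partial Hasse invariants of \cite{AG} and \cite{RX}, produce the congruences by which \cite{ERX} and \cite{RX} attach Galois representations to torsion classes.

When $F=\QQ$, the Hasse invariant is the reduction of the Eisenstein series $E_{p-1}$. For general $F$ the constant term $\zeta_F(2-p)$ intervenes, and the same construction works only if this number has $p$ in its denominator. For large $p$ this is a mod $p$ form of Leopoldt's conjecture, known as \emph{$p$-rationality} (cf.\ \cite{MN}). G.~Gras \cite{Gras} conjectures that a given number field is $p$-rational for all but finitely many $p$. To our knowledge, however, no number field with a unit of infinite order was known to be $p$-rational for infinitely many $p$.

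The first case, $F=\QQ(\sqrt5)$, is an old question about the Fibonacci numbers $F_n$. Let $\chi$ be the quadratic character modulo $5$. For $p\geq7$ the \emph{Fibonacci quotient}
\[
f_p:=F_{p-\chi(p)}/p
\]
is an integer, and $p$ is a \emph{Wall--Sun--Sun prime} if $p\mid f_p$. These primes appear in the work of D.~D.~Wall \cite{Wall} on the period of the Fibonacci sequence, and in that of Z.-H.~Sun and Z.-W.~Sun \cite{SS} on Fermat's equation. There is none below $10^{14}$ (cf.\ \cite{EJ}). Nevertheless, the proofs we know that infinitely many primes are \emph{not} of this type assume the $abc$ conjecture for number fields (cf.\ \cite{MR,Peng}), following J.~Silverman's treatment of Wieferich primes \cite{Sil}. They give about $\log x$ such primes up to $x$.

We remove the hypothesis and obtain a positive proportion. Put
\[
\delta:=1-\frac{4}{15}\Big(1+\frac{\pi}{2\sin(\pi/5)}\Big)=0.0206\ldots
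\]

\begin{theorem}\label{T:intro}
For every $r\in\QQ$, the primes $p$ with $\chi(p)f_p\not\equiv r\pmod p$ have lower natural density at least $\delta$. In particular, for $F=\QQ(\sqrt5)$ the following hold for a set of primes $p$ of lower density at least $\delta$:
\begin{enumerate}
\item $p$ is not a Wall--Sun--Sun prime;
\item the normalized Eisenstein series $E_{p-1}$ for $F$ lifts the total Hasse invariant;
\item $F$ is $p$-rational.
\end{enumerate}
\end{theorem}

This combines Theorem~\ref{T:main} with Corollaries~\ref{C:Hasse} and~\ref{C:rational}. The last of these also covers every quartic CM field containing $\sqrt5$. We prove nothing for other real quadratic fields, and we do not determine how the primes obtained divide between split and inert ones.

Let us describe the argument. By a congruence of H.~C.~Williams \cite{Williams}, $f_p$ is $\frac25\sum_{p/5<i<2p/5}1/i$ modulo $p$. Although the length of this sum grows with $p$, its endpoints are congruent to rational numbers from a fixed finite set. This lets us write down a single rational number $a_n/b_n$ that computes $\chi(p)f_p$ modulo all the primes between $5n/4$ and $5n$. The product of these primes is $e^{3.75n+o(n)}$. On the other hand, after clearing denominators and removing known common factors, $a_n$ and $b_n$ are integers of size at most $e^{3.673n}$ for large $n$. If almost all of those primes were Wall--Sun--Sun primes, the first integer would be too small to be divisible by them.

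The ingredients come from the theory of irrational numbers. The $b_n$ are, up to normalization, values of the orthogonal polynomials of J.~Wilson \cite{Wilson}, and $a_n/b_n$ are the convergents of a limiting case of a continued fraction of Ramanujan \cite[Chapter~12, Entry~35]{Berndt}. Pad\'e approximations of this kind were applied to zeta values by M.~Pr\'evost \cite{Prevost} and to $p$-adic $L$-values by F.~Beukers \cite{Beukers}. Removing common prime factors according to the fractional part of $n/p$ is a device of G.~Chudnovsky \cite{Chud} and M.~Hata \cite{Hata}. Here we use no convergence at any single place. The quantity being approximated is the element $(\chi(p)f_p)_p$ of the ring $\prod_p\FF_p/\bigoplus_p\FF_p$, in which M.~Kaneko and D.~Zagier define finite multiple zeta values (cf.\ \cite{Kaneko}).

Section 2 constructs $a_n$ and $b_n$ and gives several explicit formulas for them. Section 3 bounds their valuations, choosing for each prime the formula suited to it. Section 4 combines these bounds with the prime number theorem and deduces the consequences for $\QQ(\sqrt5)$.

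\section{Rational approximations to the Fibonacci quotient}

We first express $f_p$ as a harmonic sum, and harmonic sums as terminating hypergeometric series. We then construct the approximations.

\subsection{Setup}
From now on $F=\QQ(\sqrt5)$, with fundamental unit $\varepsilon=(1+\sqrt5)/2$. We write $v_p$ for the $p$-adic valuation and $(x)_k=x(x+1)\cdots(x+k-1)$. Congruences between rational numbers are taken in $\ZZ_{(p)}$.

The next lemma is due to Williams \cite{Williams}; we include a proof.

\begin{lemma}\label{L:Williams}
For a prime $p\geq7$ we have $f_p\equiv\frac25\sum_{p/5<i<2p/5}1/i\pmod p$.
\end{lemma}

\begin{proof}
The integer $m=p-\chi(p)$ is even, so $\varepsilon^{2m}-1=\varepsilon^m\sqrt5\,F_m$. Since $\varepsilon$ has norm $-1$, we have $\varepsilon^m\equiv\chi(p)\pmod p$. Hence
\begin{equation}\label{E:unit}
\varepsilon^{2m}\equiv1+\chi(p)\sqrt5\,pf_p\pmod{p^2}.
\end{equation}
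For a primitive fifth root of unity $y$, the binomial theorem gives
\[
\frac{(1-y)^p}{1-y^p}\equiv1-pT(y)\pmod{p^2},\qquad T(y):=\frac1{1-y^p}\sum_{k=1}^{p-1}\frac{y^k}{k},
\]
and the left side is unchanged under $y\mapsto y^{-1}$. Let $\zeta=e^{2\pi i/5}$ and $u(y)=(1-y)(1-y^{-1})$. Then $u(\zeta^2)/u(\zeta)=\varepsilon^2$ and $u(\zeta^{2p})/u(\zeta^p)=\varepsilon^{2\chi(p)}$, so
\[
\varepsilon^{2m}\equiv1-2p\big(T(\zeta^2)-T(\zeta)\big)\pmod{p^2}.
\]
For $1\leq j\leq5$ let $H_j=\sum_{(j-1)p/5<i<jp/5}1/i$, so that $H_{6-j}\equiv-H_j\pmod p$. Writing $k=jp-5i$ and $w=y^p$, we find
\[
T(y)\equiv\frac{-1}{5(1-w)}\sum_{j=1}^5w^jH_j\equiv\frac15\big(H_1-(w^2+w^3)H_2\big)\pmod p.
\]
Thus $T(\zeta^2)-T(\zeta)\equiv-\chi(p)\sqrt5\,H_2/5$. Comparing with \eqref{E:unit} gives the lemma.
\end{proof}

\begin{lemma}\label{L:terminating}
For an integer $m\geq1$, the following identity holds in $\QQ(z)$:
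\[
\sum_{j=1}^m\frac{(1-m)_{j-1}(2z+m)_{j-1}}{j\,(z)_j^2}=\frac{2}{m(2z+m-1)}\sum_{i=0}^{m-1}\frac1{z+i}.
\]
\end{lemma}

\begin{proof}
Put $\phi_j(\tau)=(z+\tau)_j(z-\tau)_j$. We have
\[
\frac{\phi_{j-1}(\tau)}{(z)_{j-1}^2}-\frac{\phi_j(\tau)}{(z)_j^2}=\frac{\tau^2\phi_{j-1}(\tau)}{(z)_j^2}.
\]
Since $\phi_m$ vanishes at $\tau=z,z+1,\dots,z+m-1$, at these points we get
\begin{equation}\label{E:Newton}
\frac2\tau=\sum_{j=1}^m\frac{2\tau\phi_{j-1}(\tau)}{(z)_j^2}.
\end{equation}
The polynomial $G_j(\tau)=(z+\tau-1)_j(z-\tau)_j$ satisfies $G_j(z)=0$ and $G_j(\tau+1)-G_j(\tau)=-2j\tau\phi_{j-1}(\tau)$. So the sum of $2\tau\phi_{j-1}(\tau)$ over the $m$ points is
\[
-G_j(z+m)/j=m(2z+m-1)(1-m)_{j-1}(2z+m)_{j-1}/j.
\]
Now sum \eqref{E:Newton} over these points.
\end{proof}

\begin{construction}\label{C:sequence}
Let $(a_n)$ and $(b_n)$ be the solutions of
\begin{equation}\label{E:rec}
(n+1)y_{n+1}=(2n+1)\big(n^2+n+\tfrac25\big)y_n-n\big(n^2-\tfrac1{25}\big)\big(n^2-\tfrac4{25}\big)y_{n-1}\qquad(n\geq1)
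\end{equation}
with $(a_0,a_1)=(0,\frac4{125})$ and $(b_0,b_1)=(1,\frac25)$. We fix $r\in\QQ$ and set
\[
y_n:=a_n-rb_n.
\]
Implied constants below may depend on $r$.
\end{construction}

\begin{remark}
The ratios $a_n/b_n$ for $n=1,2,3$ are $\frac2{25}$, $\frac19$, $\frac{184}{1425}$. Modulo $7,11,13,17$, the last one is congruent to $-3,5,-29,-152$ respectively. These are the corresponding values of $\chi(p)f_p$.
\end{remark}

\begin{lemma}\label{L:size}
No two consecutive terms of $(y_n)$ vanish, and $|y_n|\leq n!^2e^{o(n)}$.
\end{lemma}

\begin{proof}
We have $(y_0,y_1)\neq(0,0)$, and the coefficient of $y_{n-1}$ in \eqref{E:rec} is non-zero. This gives the first claim. The transition matrices of the recurrence for $y_n/n!^2$ converge to $\big(\begin{smallmatrix}2&-1\\1&0\end{smallmatrix}\big)$, whose spectral radius is $1$. So for each $\eta>0$ there is a norm for which all but finitely many of them have operator norm at most $1+\eta$.
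\end{proof}

\begin{notation}\label{N:st}
Let $\calP$ be the set of pairs $(s,t)$ of rational numbers with $\{|s|,|t|\}=\{\frac15,\frac25\}$. To such a pair we attach $c:=(1+s+t)/2\in\{\frac15,\frac25,\frac35,\frac45\}$ and
\[
h_k:=\frac{(c)_k^2}{(1+s)_k(1+t)_k},\qquad
g_j:=\frac{(1+s)_{j-1}(1+t)_{j-1}}{j\,(c)_j^2},\qquad
S_k:=\sum_{j=1}^kg_j.
\]
For $n,k\geq0$ we also put
\[
A(n,k):=(-1)^k\binom nk\binom{n+k}k=\frac{(-1)^k(n-k+1)_{2k}}{k!^2},\qquad A(n,-1):=0.
\]
\end{notation}

\begin{proposition}\label{P:formula}
For every $(s,t)\in\calP$ and every $n\geq0$, we have
\begin{equation}\label{E:formula}
y_n=-(1+s)_n(1+t)_n\sum_{k=0}^nA(n,k)\,h_k\Big(r+\frac2{125}S_k\Big).
\end{equation}
\end{proposition}

\begin{proof}
We have $(1+s)(1+t)-2c^2=(1-s^2-t^2)/2=2/5$, and the cases $n=0,1$ follow directly. For $n\geq1$ put
\[
\alpha=(n+1)(n+1+s)(n+1+t),\qquad\beta=(2n+1)(n^2+n+\tfrac25),\qquad\gamma=n(n-s)(n-t).
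\]
Then $\alpha+\gamma=(2n+1)\big(n^2+n+(1+s)(1+t)\big)=\beta+2(2n+1)c^2$. We claim that for $k\geq0$,
\begin{multline}\label{E:contiguous}
\alpha A(n+1,k)-\beta A(n,k)+\gamma A(n-1,k)\\
=2(2n+1)\big[(c+k)^2A(n,k)-(k+s)(k+t)A(n,k-1)\big].
\end{multline}
The case $k=0$ has just been noted. For $k\geq1$ let $B=-A(n,k-1)/k^2$. Then
\begin{gather*}
A(n,k)=(n+k)(n-k+1)B,\\
A(n+1,k)-A(n,k)=2k(n+k)B,\qquad A(n-1,k)-A(n,k)=-2k(n-k+1)B.
\end{gather*}
So \eqref{E:contiguous} follows from
\[
(n+k)\alpha-(n-k+1)\gamma=(2n+1)\big[(2c+k)(n+k)(n-k+1)+k(k+s)(k+t)\big],
\]
in which both sides equal $(2n+1)\big[n(n+1)(2c+k)+k(1+s)(1+t)\big]$.

The numbers $u_k=h_k(r+\frac2{125}S_k)$ satisfy
\[
(k+1+s)(k+1+t)u_{k+1}-(c+k)^2u_k=\frac{2}{125(k+1)}.
\]
Let $Y_n=\sum_kA(n,k)u_k$. Multiplying \eqref{E:contiguous} by $u_k$ and summing over $k$ gives
\[
\alpha Y_{n+1}-\beta Y_n+\gamma Y_{n-1}=-\frac{4(2n+1)}{125}\sum_{k}\frac{A(n,k)}{k+1}.
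\]
The last sum is the integral over $[0,1]$ of $\frac1{n!}\frac{d^n}{dx^n}\big(x^n(1-x)^n\big)$, so it is zero. It follows that $(1+s)_n(1+t)_nY_n$ satisfies \eqref{E:rec}, which proves the proposition.
\end{proof}

\section{Divisibility of the approximations}

The left side of \eqref{E:formula} does not depend on $(s,t)$, so we may choose this pair according to the prime. One choice gives a divisibility valid for every $r$. The opposite choice gives one more factor of $p$ when $r\equiv\chi(p)f_p$.

\begin{notation}\label{N:p}
For a prime $p\geq7$, let $L$ and $M$ be the integers nearest to $p/5$ and $2p/5$, and put
\[
s_p:=L-p/5,\qquad t_p:=M-2p/5,\qquad c_p:=(1+s_p+t_p)/2.
\]
For $p\equiv1,2,3,4\pmod5$ the pair $(5s_p,5t_p)$ is $(-1,-2)$, $(-2,1)$, $(2,-1)$, $(1,2)$ respectively. Thus $(s_p,t_p)\in\calP$ and $s_pt_p=2\chi(p)/25$. The number
\[
C:=p/5-c_p=(p-1-L-M)/2
\]
is an integer, because $2C$ and $5C$ are. Since $c_p$ and $c_p-s_p$ lie between $0$ and $1$, we have
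\begin{equation}\label{E:CLM}
C=\lfloor p/5\rfloor,\qquad C+L=\lfloor2p/5\rfloor,\qquad1\leq C\leq L<M<p/2.
\end{equation}
Modulo $p$ we have $s_p\equiv L$, $t_p\equiv M$ and $c_p\equiv-C$. Finally, set
\[
e_p(n):=\Big\lfloor\frac{n+L}p\Big\rfloor+\Big\lfloor\frac{n+M}p\Big\rfloor-2\Big\lfloor\frac np\Big\rfloor\geq0.
\]
\end{notation}

\begin{lemma}\label{L:blocks}
Let $p\geq7$ with $p^2>5n+2$, and take $(s,t)=(s_p,t_p)$. For $0\leq k\leq n$ we have $v_p(h_k)\geq0$ and $v_p(h_kS_k)\geq-1$. If moreover $k<p-M$, then $v_p(h_kS_k)\geq0$.
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. For $1\leq j\leq n$, each of $j$, $j+s$, $j+t$ and $c+j-1$ is one fifth of a positive integer less than $p^2$. So each has valuation $0$ or $1$. Write $j=ap+i$ with $a\geq0$ and $1\leq i\leq p$. Counting the factors divisible by $p$ gives
\begin{align*}
v_p(h_j)&=2\cdot\mathbf 1_{i>C}-\mathbf 1_{i\geq p-M}-\mathbf 1_{i\geq p-L},\\
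v_p(g_j)&=-2\cdot\mathbf 1_{i>C}+\mathbf 1_{i>p-M}+\mathbf 1_{i>p-L}-\mathbf 1_{i=p}.
\end{align*}
Thus $v_p(h_j)\geq0$. Also $v_p(g_j)\geq-1$, except in the blocks $C<i\leq p-M$, where $v_p(g_j)=-2$.

We claim that the double poles cancel over a complete block: if $m=p-M$ and $ap+m\leq n$, then
\begin{equation}\label{E:block}
v_p\Big(\sum_{i=C+1}^{m}g_{ap+i}\Big)\geq-1.
\end{equation}
The number $\varpi=c+ap+C$ has valuation $1$, the number $h_{ap}$ is a $p$-adic unit, and
\[
h_{ap}\,g_{ap+i}=\frac{(1+s+ap)_{i-1}(1+t+ap)_{i-1}}{(i+ap)\,(c+ap)_i^2}.
\]
For $1\leq i\leq m$ consider the rational function
\[
R_i(z)=(z+C)^2\,\frac{(1-m)_{i-1}(2z+m)_{i-1}}{i\,(z)_i^2}.
\]
It is regular at $z=-C$, and vanishes there if $i\leq C$. We have $t\equiv-m$, $c\equiv-C$ and $s\equiv L=m-2C-1$ modulo $p$. For $C<i\leq m$, the only factors of $(i+ap)(c+ap)_i^2$ that are not units are the two copies of $\varpi$. Therefore
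\[
\varpi^2h_{ap}\,g_{ap+i}\equiv R_i(-C)\pmod p\qquad(C<i\leq m).
\]
The right side of Lemma~\ref{L:terminating} has only a simple pole at $z=-C$, since $m-2C-1=L\neq0$. Hence $\sum_{i=1}^mR_i(-C)=0$, and \eqref{E:block} follows.

Now write $k=ap+i$ in the same way. If $C<i<p-M$, then $v_p(h_k)=2$ and $v_p(S_k)\geq-2$, so $v_p(h_kS_k)\geq0$. Otherwise every block that meets the sum $S_k$ is complete, so $v_p(S_k)\geq-1$. Finally, $S_k$ is $p$-integral for $k\leq C$. These three cases give both bounds.
\end{proof}

\begin{proposition}\label{P:general}
Let $p\geq7$ with $p^2>5n+2$, and suppose that $r$ is $p$-integral. Then
\[
v_p(y_n/n!^2)\geq e_p(n)-\mathbf 1_{p\leq n}.
\]
\end{proposition}

\begin{proof}
Use \eqref{E:formula} with $(s,t)=(s_p,t_p)$. The factor $(1+s)_n(1+t)_n/n!^2$ has valuation $e_p(n)$. By Lemma~\ref{L:blocks}, every term of the sum has valuation at least $-1$, and the terms with $k<p-M$ are $p$-integral. If $n<p$, the remaining terms have $p/2<k\leq n<p$. Then $p$ divides $\binom{n+k}k$, so these terms are $p$-integral as well.
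\end{proof}

\begin{proposition}\label{P:extra}
Let $p\geq7$ with $L\leq n<p-L$, and suppose that $r\equiv\chi(p)f_p\pmod p$. Then
\[
v_p(y_n/n!^2)\geq e_p(n)+1.
\]
\end{proposition}

\begin{proof}
Here $n!$ is a $p$-adic unit and $e_p(n)=\mathbf 1_{n\geq p-M}$. We now take $(s,t)=(-s_p,-t_p)$, so that
\[
s\equiv-L,\qquad t\equiv-M,\qquad c=1-c_p\equiv C+1\pmod p.
\]
Since $C+n\leq L+n<p$, the denominators $j(c)_j^2$ are units for $j\leq n$. So $S_k$ is $p$-integral for $k\leq n$. For $j>L$, the numerator of $g_j$ contains the factor $L+s\equiv0$. Apply Lemma~\ref{L:terminating} with $m=L$ and $z=C+1$, for which $2z+m-1=p-M\equiv t$. By \eqref{E:CLM} and Lemma~\ref{L:Williams} we obtain, for $L\leq k\leq n$,
\[
S_k\equiv S_L\equiv-\frac2{st}\sum_{i=C+1}^{C+L}\frac1i\equiv-25\chi(p)\cdot\frac52f_p\equiv-\frac{125}2\,r\pmod p.
\]

By \eqref{E:formula}, the number $-y_n$ is the sum over $0\leq k\leq n$ of $(c)_k^2U_kV_k$, where
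\[
U_k=\Big(r+\frac2{125}S_k\Big)\prod_{i=k+1}^n(i+s),\qquad V_k=A(n,k)\prod_{i=k+1}^n(i+t).
\]
All these factors are $p$-integral. Each $U_k$ is divisible by $p$: for $k\geq L$ this is the congruence above, and for $k<L$ the product contains $L+s$. If $n\geq p-M$, each $V_k$ is divisible by $p$ too. Indeed, for $k<M$ the product contains $M+t$, while for $k\geq M$ we have $n+k\geq p$, so $p$ divides $\binom{n+k}k$.
\end{proof}

For the remaining primes a crude bound suffices.

\begin{lemma}\label{L:small}
For $n\geq2$ we have $v_5(y_n/n!^2)\geq-\frac52n-O(\log n)$. For $p\neq5$ we have $v_p(y_n/n!^2)\log p\geq-O(\log n)$, uniformly in $p$.
\end{lemma}

\begin{proof}
Use \eqref{E:formula} with any $(s,t)\in\calP$, and note that $1/g_j=j(j+s)(j+t)h_j$.

At $5$, the $h_k$ are units and $v_5(g_j)=2-v_5(j)$. The factor $(1+s)_n(1+t)_n$ has valuation $-2n$, and $v_5(n!^2)\leq n/2$. This gives the first bound.

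Let $p\neq5$, let $x\in\{1,c,1+s,1+t\}$, and let $k\leq n$. The number of factors of $(x)_k$ divisible by $p^e$ differs from $k/p^e$ by at most $1$, and is zero if $p^e>5n+2$. Hence $|v_p((x)_k/k!)|\log p=O(\log n)$. The same estimate then holds for $h_k$, for $g_j$ and for $(1+s)_n(1+t)_n/n!^2$. This gives the second bound.
\end{proof}

\section{Application to Wall--Sun--Sun primes and to the Hasse invariant}

\subsection{Counting primes}
Let $\calW_r$ be the set of primes $p\geq7$ for which $r$ is $p$-integral and $\chi(p)f_p\equiv r\pmod p$. Put
\[
\Lambda:=\sum_{m\geq0}\Big(\frac1{m+3/5}+\frac1{m+4/5}-\frac2{m+1}\Big)=2\psi(1)-\psi(3/5)-\psi(4/5),
\]
where $\psi=\Gamma'/\Gamma$. The multiplication and reflection formulas give $\sum_{j=1}^4\psi(j/5)=4\psi(1)-5\log5$ and $\psi(1-x)-\psi(x)=\pi\cot\pi x$. Therefore
\begin{equation}\label{E:theta}
\theta:=1+\frac52\log5-\Lambda=1+\frac\pi2\Big(\cot\frac\pi5+\cot\frac{2\pi}5\Big)=1+\frac\pi{2\sin(\pi/5)}=3.6723\ldots
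\end{equation}

\begin{theorem}\label{T:main}
As $x\to\infty$, we have
\[
\sum_{p\in\calW_r,\ x/4<p\leq x}\log p\leq\frac\theta5\,x+o(x).
\]
Consequently $\calW_r$ has upper natural density at most $4\theta/15=1-\delta$ in the set of primes.
\end{theorem}

\begin{proof}
Let $n$ tend to infinity through integers with $y_n\neq0$. By Lemma~\ref{L:size},
\begin{equation}\label{E:product}
\sum_pv_p(y_n/n!^2)\log p=\log|y_n/n!^2|\leq o(n).
\end{equation}
We bound the left side from below. By Lemma~\ref{L:small}, the primes with $p^2\leq5n+2$ contribute at least $-\frac52n\log5-O(\sqrt n\log n)$. For large $n$ they include $2$, $3$, $5$ and the primes dividing the denominator of $r$.

Proposition~\ref{P:general} applies to all the other primes. If $5(n+1)/4\leq p\leq5n$, then $L\leq n<p-L$, so Proposition~\ref{P:extra} applies to the elements of $\calW_r$ in this range. Let $W(n)$ be the sum of $\log p$ over these elements. The primes with $p^2>5n+2$ thus contribute at least
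\[
W(n)+\sum_{p^2>5n+2}e_p(n)\log p-\sum_{p\leq n}\log p.
\]

Fix $m\geq0$. If $n/(m+1)<p\leq(n-1)/(m+3/5)$, then $\lfloor n/p\rfloor=m$ and $\lfloor(n+M)/p\rfloor=m+1$, because $M>2p/5-1$. The same holds with $3/5$ and $M$ replaced by $4/5$ and $L$. Apply the prime number theorem to these intervals for $m\leq m_0$, discard the other terms, which are non-negative, and let $m_0$ grow. This gives
\[
\sum_{p^2>5n+2}e_p(n)\log p\geq\Lambda n-o(n).
\]
Also $\sum_{p\leq n}\log p=n+o(n)$. So \eqref{E:product} and \eqref{E:theta} give
\[
W(n)\leq\theta n+o(n).
\]

By Lemma~\ref{L:size}, for each large $x$ there is an $n=x/5+O(1)$ with $y_n\neq0$. The sum in the theorem is $W(n)+O(\log x)$, which proves the first statement. Adding the estimates for $x,x/4,x/16,\dots$ gives $\sum_{p\in\calW_r,\,p\leq x}\log p\leq\frac{4\theta}{15}x+o(x)$. The second statement follows by partial summation.
\end{proof}

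\subsection{Eisenstein series}
The field $F$ has narrow class number one. Let $\gothd$ be its different. For even $k\geq2$, the normalized Eisenstein series of level one and parallel weight $k$ is
\[
E_k=1+\frac4{\zeta_F(1-k)}\sum_{0\ll\nu\in\gothd^{-1}}\sigma_{k-1}(\nu\gothd)\,q^\nu,
\]
where $\sigma_{k-1}$ sums the $(k-1)$st powers of the norms of the ideal divisors. We use two standard facts (cf.\ \cite{AG}). The total Hasse invariant has parallel weight $p-1$ and $q$-expansion $1$. By the $q$-expansion principle, a form of level one is defined over $\ZZ_{(p)}$ if and only if its $q$-expansion is, and a form modulo $p$ of given weight is determined by its $q$-expansion.

\begin{corollary}\label{C:Hasse}
For $p\geq7$, the series $E_{p-1}$ lifts the total Hasse invariant if and only if $p\nmid f_p$. This holds for a set of primes of lower density at least $\delta$.
\end{corollary}

\begin{proof}
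By the facts above, $E_{p-1}$ is such a lift exactly when $v_p(\zeta_F(2-p))<0$. We have $\zeta_F(2-p)=\zeta(2-p)L(2-p,\chi)$, and $v_p(\zeta(2-p))=-1$ by the theorem of von Staudt and Clausen. It is therefore enough to check the classical congruence $L(2-p,\chi)\equiv\chi(p)f_p\pmod p$.

Let $B(x)$ be the Bernoulli polynomial of degree $p-1$. Then $B(x)-B(0)$ has $p$-integral coefficients, and $B(1-x)=B(x)$. With Notation~\ref{N:p}, we get modulo $p$
\[
\sum_{i=C+1}^{C+L}i^{p-2}=\frac{B(C+L+1)-B(C+1)}{p-1}\equiv B(c_p)-B(c_p-s_p)=\chi(p)\big(B(\tfrac15)-B(\tfrac25)\big).
\]
On the other hand,
\[
L(2-p,\chi)=-\frac{5^{p-2}}{p-1}\sum_{j=1}^4\chi(j)B(j/5)\equiv\frac25\big(B(\tfrac15)-B(\tfrac25)\big).
\]
Lemma~\ref{L:Williams} now gives the congruence. The density statement is Theorem~\ref{T:main} with $r=0$.
\end{proof}

\subsection{Galois groups with restricted ramification}
Let $K$ be a number field with $r_2$ complex places, and let $G_{K,p}$ be the Galois group of its maximal pro-$p$ extension unramified outside $p$. For odd $p$, one calls $K$ \emph{$p$-rational} if $G_{K,p}^{\mathrm{ab}}\cong\ZZ_p^{r_2+1}$. This is equivalent to $G_{K,p}$ being a free pro-$p$ group (cf.\ \cite{MN}).

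\begin{corollary}\label{C:rational}
Let $K$ be $\QQ(\sqrt5)$ or a quartic CM field containing it. Then $K$ is $p$-rational for a set of primes $p$ of lower density at least $\delta$.
\end{corollary}

\begin{proof}
By Theorem~\ref{T:main}, it suffices to treat a prime $p\geq7$ that divides none of $f_p$, the class number of $K$ and the discriminant of $K$. Let $U=1+p(\calO_K\otimes\ZZ_p)$. It is a free $\ZZ_p$-module of rank $[K:\QQ]$, and $U^p=1+p^2(\calO_K\otimes\ZZ_p)$. Class field theory identifies $G_{K,p}^{\mathrm{ab}}$ with the quotient of $U$ by the image of $\calO_K^\times\otimes\ZZ_p$.

The unit $\varepsilon$ and the roots of unity generate a subgroup of $\calO_K^\times$ of index at most $2$, and $K$ has no root of unity of order $p$. So this image is generated by $\varepsilon^{2(p-\chi(p))}$. By \eqref{E:unit}, that element is not in $U^p$. The quotient is therefore free of rank $[K:\QQ]-1=r_2+1$.
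\end{proof}

\end{document}
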